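\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Circ}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}~}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
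\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\setcounter{section}{-1}

\title[Serre dimension and derived field theories]{The Serre dimension
  of a smooth and proper algebra, and semisimplicity of derived
  topological field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth and proper algebras in chain complexes over an
algebraically closed field of characteristic zero.
These are the fully dualizable objects of the Morita category of
$E_1$-algebras.
We prove that the upper Serre dimension of such an algebra bounds the
degrees of its Hochschild homology.
We also prove that it is less than $1$ only for path algebras of Dynkin
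quivers, up to Morita equivalence.
In particular, it is not negative for a non-zero algebra, and it is
zero only in the semisimple case.
It follows that every once-extended topological field theory of
dimension at least $3$ with values in differential graded categories is
semisimple.
\end{abstract}

\maketitle

\section{Introduction}
\setcounter{subsubsection}{-1}
\setcounter{equation}{-1}

\subsubsection{}

An $E_n$-algebra determines, through the topological chiral homology,
an $n$-dimensional topological field theory in the higher Morita
category $\Alg_n$ \cite{tft,gs}.
Matsuoka \cite{matsuoka} has shown that, in a complete filtered
category, the Koszul duality carries the theories of positive algebras
to theories built from coalgebras.
These theories assign chain complexes to closed $n$-manifolds.
To obtain numerical invariants, one has to extend a theory to dimension
$n+1$.
The finiteness conditions under which this is possible are now known
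\cite{bv,sss}.

It remains to ask what the use of chain complexes achieves once such an
extension exists.
The top three levels of the extension form a \emph{once-extended}
theory with values in the Morita category of differential graded (dg)
algebras \cite{haugseng}.
If one uses ordinary algebras or linear categories instead, then the
values of a once-extended theory in codimension $2$ are semisimple
\cite{tillmann,bdsv}.
This fact underlies both the classification of $3$-dimensional theories
by modular categories \cite{bdsv}, and Reutter's theorem that
once-extended $4$-dimensional theories do not detect exotic smooth
structures \cite{reutter}.
Dg categories are the natural way to try to avoid semisimplicity.
See \cite{negron,svd} for recent work on derived theories in dimensions
$3$ and $4$.

In dimension $2$ the attempt succeeds.
Framed theories correspond to smooth and proper dg algebras, and every
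smooth projective variety gives one.
The dimension of the variety can be read off from the Serre functor,
which is the effect of rotating the framing.
In dimension $3$, the same rotation has order two.
The question therefore becomes whether the dimension measured by the
Serre functor behaves like a dimension for an arbitrary smooth and
proper algebra.
The difficulty is that such an algebra may have homology in degrees of
both signs, and comes with no t-structure or positive filtration.

\subsubsection{}

Let $k$ be an algebraically closed field of characteristic $0$.
We call the category of perfect modules over a smooth and proper dg
$k$-algebra a \emph{saturated} category.
We write $\dim\cC$ for the upper Serre dimension of Elagin and Lunts
\cite{el} (Definition \ref{def:dim}).
If the Serre functor satisfies $S^a\simeq[b]$ with $a>0$, and
$\cC\ne0$, then $\dim\cC=b/a$.
Our first main theorem is the following.

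\begin{theorem}[Theorem \ref{thm:ade}]\label{intro:ade}
A non-zero saturated category $\cC$ has $\dim\cC<1$ if and only if it
is a finite product of categories $\Perf(kQ)$, with $Q$ a Dynkin quiver
of type $A$, $D$ or $E$.
Hence $\dim\cC\ge0$ always, the values below $1$ are
\[
0,\ \tfrac13,\ \tfrac12,\ \tfrac35,\ \dots,\ 1-\tfrac2h,\ \dots,
\]
and $\dim\cC=0$ only if $\cC\simeq\Perf(k)^r$ for some $r$.
\end{theorem}

This is a form, for fully extended $2$-dimensional topological
theories, of the ADE classification of $N=2$ theories with $\hat c<1$
in physics \cite{cv}.
To our knowledge, it was not known even that a saturated Calabi--Yau
category has non-negative dimension.

The vanishing of the Hodge numbers $h^{p,q}$ of a variety $X$ for
$|p-q|>\dim X$ also generalizes.

\begin{theorem}[Theorem \ref{thm:hh}, Corollary \ref{cor:cy}]
\label{intro:hh}
Let $\cC$ be saturated.
Then $\HH_i(\cC)=0$ for $|i|>\dim\cC$.
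If $S\simeq[d]$, then $\HH^i(\cC)=0$ unless $0\le i\le2d$, and
$\HH^0(\cC)$ is a product of copies of $k$.
\end{theorem}

\subsubsection{}

Our second main theorem answers the question above.

\begin{theorem}[Theorem \ref{thm:tft}]\label{intro:tft}
Let $Z$ be a once-extended topological field theory with values in the
Morita category of dg $k$-categories.
Assume it is framed of dimension $n\ge3$, or oriented of dimension
$n\ge2$.
Then for every closed $(n-2)$-manifold $N$ with the corresponding
structure, $Z(N)$ is Morita equivalent to $k^r$ for some $r\ge0$.
\end{theorem}

This applies to every extension to dimension $n+1$ of the theory of an
$E_n$-algebra in chain complexes, for $n\ge2$.
It applies equally to fully extended theories built from monoidal or
braided dg categories, when their values in codimension $2$ are
compactly generated.

The $\Z$-grading is essential for Theorem \ref{intro:ade}.
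The matrix factorizations of an isolated hypersurface singularity in an
even number of variables form a smooth and proper $\Z/2$-graded
category with $S\simeq\id$, which is in general not semisimple.
Smoothness is essential too, since the square-zero algebra
$k\oplus k[e]$ has Serre functor $[-e]$.
We do not settle the case of positive characteristic.

\subsubsection{}

All three theorems come from one inequality, Theorem \ref{thm:trace}.
Let $F$ be an endofunctor of a saturated category, and let
$x\colon E\to FE$ have non-zero trace in the Hochschild homology.
If the $h$-th Massey power of $x$ is defined, then the powers of $F$
raise the top homological degree at a rate of at least $1-2/h$.

To prove this, we lift the situation to a localization of the sphere
spectrum.
The Frobenius of the topological Hochschild homology then shows that the
$C_p$-equivariant $p$-th power of $x$ is non-zero for large primes $p$.
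The hypothesis on Massey powers makes this class factor through the
Hochschild homology of the Koszul dual of $\Fp[y]/y^h$.
That complex is highly connective in weight $p$, so it supplies the
positivity which the category itself lacks.
For Theorem \ref{intro:ade}, we take for $x$ the connecting map of an
Auslander--Reiten triangle.
We show that, outside the Dynkin case, all its Massey powers are
defined.

\subsection*{Outline}
\textbf{Section \ref{sec:terminology}} fixes conventions.

In \textbf{Section \ref{sec:trace}}, we prove the inequality for traces.

In \textbf{Section \ref{sec:serre}}, we apply it to the Serre functor,
and prove Theorems \ref{intro:ade} and \ref{intro:hh}.

In \textbf{Section \ref{sec:tft}}, we prove Theorem \ref{intro:tft}.

\subsection*{Notes on the relation to other work}
The closest earlier result to Theorem \ref{intro:ade} known to us is
due to Kikuta, Ouchi and Takahashi \cite{kot}.
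They characterize the Dynkin categories by the existence of a stability
condition of global dimension less than $1$.
Examples of Serre dimensions are computed in \cite{el}, and Calabi--Yau
categories of geometric origin are studied in \cite{kuznetsov}.

Reduction modulo $p$ as a source of vanishing theorems goes back to
Deligne, Illusie and Raynaud \cite{di}.
The non-commutative Cartier isomorphism, and the idea of obtaining it
from the sphere spectrum, are due to Kaledin \cite{kaledin}; see also
Mathew \cite{mathew}.
Versions with coefficients are due to Lipshitz and Treumann \cite{lt}
and Lawson \cite{lawson}, and we claim no novelty for Proposition
\ref{prop:cartier}.
The construction in Lemma \ref{lem:ladder} is the ladder of Igusa and
Todorov \cite{it} and Iyama \cite{iyama}.
The last step of the classification is a theorem of Xiao and Zhu
\cite{xz} and Amiot \cite{amiot}.

\section{Terminology and notations}
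\label{sec:terminology}
\setcounter{subsubsection}{-1}
\setcounter{equation}{-1}

\subsubsection{}

Complexes are $\Z$-graded homologically, and $\pi_i$ denotes homology.
Tensor products and $\Hom$ are derived.
We put $\Top X=\sup\{i\mid\pi_iX\ne0\}$, and write $X^*$ for the linear
dual.
The circle group is $\Circ$, and the sphere spectrum is $\Sph$.

\subsubsection{}

An associative algebra $A$ over an $E_\infty$-ring $R$ is
\textbf{proper} if it is a perfect $R$-module.
It is \textbf{smooth} if it is a perfect module over
$A^e=A^\op\otimes_RA$.
For a bimodule $M$, we write $M^m$ for its $m$-th tensor power over
$A$, and $\HH(A;M)=M\otimes_{A^e}A$.
For $R=\Sph$ we write $\THH$.
The group $C_m$ acts on $\HH(A;M^m)$ by cyclic permutation.
Equivariance is always meant in the Borel sense.

\subsubsection{}

Over a field, a category $\cC$ is \textbf{saturated} if it is the
category $\Perf(A)$ of perfect right modules over a smooth and proper
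algebra $A$.
One may take $A=\End(G)$ for any \textbf{generator} $G$, meaning an
object which generates $\cC$ as a thick subcategory.
An \textbf{endofunctor} of $\cC$ means a functor $F=-\otimes_AM$ with
$M$ a perfect bimodule.
We put $\HH(\cC;F)=\HH(A;M)$.
Each object $E$ has a \textbf{trace} map
\[
\tr\colon\Hom(E,FE)\longrightarrow\HH(\cC;F).
\]
If $E=eA$ for an idempotent $e$, this is $eMe\to M\to\HH(A;M)$.

The \textbf{Serre functor} $S$ is given by the invertible bimodule
$A^*$.
It satisfies $\Hom(X,Y)^*\simeq\Hom(Y,SX)$.

\section{Traces and the dimension of an endofunctor}
\label{sec:trace}
\setcounter{subsection}{-1}
\setcounter{equation}{-1}

\subsection{Introduction}

In this section, $k$ is any field of characteristic $0$, and $\cC$ is a
saturated category over $k$.
After three preparatory subsections, we prove Theorem \ref{thm:trace}.

\subsection{Dimension}

\begin{definition}[\cite{el}]\label{def:dim}
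The \textbf{dimension} of an endofunctor $F$ of $\cC$ is
\[
\dim F=\limsup_{m\to\infty}\frac1m\Top\Hom(G,F^mG),
\]
where $G$ is a generator.
We put $\dim\cC=\dim S$.
\end{definition}

A change of generator changes $\Top\Hom(G,F^mG)$ by a bounded amount,
so $\dim F$ is well-defined.
We have $\dim F[i]=\dim F+i$.
If $F=-\otimes_AM$, then $\dim F=\limsup\frac1m\Top M^m$.

Say that $A$ has \textbf{cells of degree at most $c$} if, as a
bimodule, it is a retract of a finite iterated extension of bimodules
$A^e[i]$ with $i\le c$.
A smooth algebra has this property for some $c$, and base change
preserves it.

\begin{lemma}\label{lem:subadditive}
Let $A$ be an algebra over a field, with cells of degree at most $c$.
For a bimodule $M$, put $t_m=\Top M^m+c$.
Then $\Top\HH(A;M^m)\le t_m$, and $t_{a+b}\le t_a+t_b$.
\end{lemma}
\begin{proof}
For any bimodule $N$, the complex $N\otimes_{A^e}A$ is a retract of an
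iterated extension of complexes $N[i]$ with $i\le c$.
Take $N=M^m$, and $N=M^a\otimes M^b$ with the inner actions.
\end{proof}

In particular, $\dim F\le t_m/m$ for every $m\ge1$.
Thus a strict upper bound for $\dim F$ can be verified on a single
power of $M$.
This will allow us to preserve it under specialization.

\begin{lemma}[\cite{toen,mathew}]\label{lem:descend}
Let $R$ be a filtered colimit of $E_\infty$-rings $R_i$.
Then a smooth and proper $R$-algebra is the base change of a smooth and
proper $R_i$-algebra for some $i$.
\end{lemma}
\begin{proof}
We recall the argument.
A smooth and proper algebra is compact as an algebra, and a compact
algebra is smooth \cite[Section 3]{ag}.
So the given algebra $A$ descends to a compact, hence smooth,
$R_i$-algebra $A_i$.
Increasing $i$, we can descend the underlying module of $A$ to a
perfect $R_i$-module $P$.
By compactness, we can also descend the action of $A$ on itself to an
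action of $A_i$ on $P$.
Smoothness makes $P$ a perfect $A_i$-module.
The perfect modules $A_i$ and $P$ become equivalent over $R$, hence
over some $R_j$.
Then $A_j$ is proper.
\end{proof}

Perfect bimodules, maps between them, and homotopies between maps also
descend, by compactness.
In particular, so does a bound $c$ on the degrees of cells.

\subsection{Massey powers}

Let $F$ be an endofunctor, and put $\tau=F[-1]$.
We make $\tau$ a strict dg functor by choosing a cofibrant bimodule.
For an object $E$, the complex $\bigoplus_{j\ge0}\Hom(E,\tau^jE)$ is
then a dg algebra, graded by the \textbf{weight} $j$.
The product is $uv=\tau^b(u)\circ v$ for $v$ of weight $b$.
A morphism $x\colon E\to FE$ is a class of weight $1$ and degree $-1$.

\begin{definition}\label{def:massey}
Let $h\ge2$.
We say that \textbf{the $h$-th Massey power of $x$ is defined} if there
are elements $x_j$ of weight $j$ and degree $-1$, for $1\le j<h$, such
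that $x_1$ represents $x$, and
\begin{equation}\label{eq:mc}
dx_j+\sum_{a+b=j}x_ax_b=0.
\end{equation}
\end{definition}

For $h=2$ this is no condition.
For $h=3$ it says that $F(x)\circ x=0$.

The free ring on $x_1,\dots,x_{h-1}$ with the differential
\eqref{eq:mc} is the cobar construction of the coalgebra dual to
$\Z[y]/y^h$.
In other words, it is the Koszul dual of $\Z[y]/y^h$.
Raising the degrees in each weight $w$ by $w$ is a monoidal functor on
weight graded complexes.
Let $U_h$ be the image of this Koszul dual under that functor.
Thus $x_j\in U_h$ has degree $j-1$.
We indicate the part of weight $w$ by a subscript $(w)$.

\begin{lemma}\label{lem:connective}
Let $\delta=1-2/h$.
Over any field, the homology of $\HH(U_h)_{(w)}$ lies in degrees at
least $\delta w-1$.
\end{lemma}
\begin{proof}
The periodic resolution shows that the $\Ext$ algebra of the truncated
polynomial algebra has, for each $i\ge0$, one basis element of weight
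$hi$ and degree $-2i$, and one of weight $hi+1$ and degree $-2i-1$.
So the homology of $(U_h)_{(w)}$ lies in degrees at least
$\delta w-1$.
Since $U_h$ is free on the $x_j$ as a graded algebra, $\HH(U_h)$ is a
finite iterated extension of $U_h$ and the complexes
$U_h\otimes x_j[1]$.
The element $x_j[1]$ has weight $j$ and degree $j\ge\delta j$.
\end{proof}

For a bimodule $M$, let $T_A(M)=\bigoplus_{w\ge0}M^w$ be the tensor
algebra, graded by weight.
We shall use the standard $\Circ$-equivariant equivalence
\begin{equation}\label{eq:tensor}
\HH(T_A(M))_{(w)}\simeq\Ind_{C_w}^{\Circ}\HH(A;M^w)\qquad(w\ge1),
\end{equation}
which is natural in the pair $(A,M)$; see for instance \cite{raskin}.
In terms of the topological chiral homology, it expresses that the
space of $w$ distinct unordered points on a circle is equivalent to
$\Circ/C_w$.

\subsection{The Frobenius}

Let $p$ be a prime.
For a ring spectrum $A$ and a bimodule $M$, there is a map
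\[
\varphi\colon\THH(A;M)\longrightarrow\THH(A;M^p)^{tC_p}.
\]
It is natural in the pair $(A,M)$, and for $A=\Sph$ it is the Tate
diagonal of $M$ \cite{lm,ns,kmn}.
These are the only properties of $\varphi$ which we use.

Write $A_p=A\otimes\Fp$ and $M_p=M\otimes\Fp$.
Then $\THH(A;M^w)\otimes\Fp$ is the Hochschild homology
$\HH(A_p;M_p^w)$ over $\Fp$.
So $\varphi$ extends to an $\Fp^{tC_p}$-linear map
\begin{equation}\label{eq:cartier}
\HH(A_p;M_p)\otimes_{\Fp}\Fp^{tC_p}\simeq\THH(A;M)\otimes\Fp^{tC_p}
\longrightarrow\HH(A_p;M_p^p)^{tC_p}.
\end{equation}

\begin{proposition}\label{prop:cartier}
Let $A$ be smooth and proper over $\Sph[1/N]$, where $p\nmid N$, and
let $M$ be a perfect bimodule.
Then \eqref{eq:cartier} is an equivalence.
\end{proposition}
\begin{proof}
The source is exact in $M$.
So is the target, by the argument of \cite[Proposition III.1.1]{ns}.
Namely, a fibre sequence $M'\to M\to M''$ induces a finite
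$C_p$-equivariant filtration of $\HH(A_p;M_p^p)$.
Its first and last quotients are the values at $M'$ and $M''$.
The other quotients are induced from the trivial group, so their Tate
constructions vanish.

It therefore suffices to treat $M=A\otimes A$.
Consider the map of pairs $(\Sph,A)\to(A,A\otimes A)$ given by
$a\mapsto a\otimes1$.
For every $w\ge1$, it induces an equivalence
$A^{\otimes w}\to\THH(A;M^w)$.
By naturality, we are reduced to the map
\[
X\otimes\Fp^{tC_p}\longrightarrow(X^{\otimes p}\otimes\Fp)^{tC_p}
\]
for the spectrum $X=A$.
This is a transformation of exact functors of $X$.
It is an equivalence for $X=\Sph$, and so for $X=\Sph[1/N]$.
Since $A$ is a perfect $\Sph[1/N]$-module, the result follows.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{thm:trace}
Let $\cC$ be a saturated category over a field of characteristic $0$,
and let $F$ be an endofunctor.
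Let $x\colon E\to FE$ be a morphism with $\tr x\ne0$ in
$\HH_0(\cC;F)$.
If the $h$-th Massey power of $x$ is defined, then
\[
\dim F\ge1-\frac2h.
\]
In particular, $\dim F\ge0$ always, and $\dim F\ge1/3$ if
$F(x)\circ x=0$.
\end{theorem}
\begin{proof}
Put $\delta=1-2/h$, and suppose that $\dim F<\delta$.

\step{0}
Take $A=\End(E\oplus G)$ for a generator $G$, so that $E=eA$ for a
strict idempotent $e$.
Write $F=-\otimes_AM$.
Then $\Hom(E,F^jE)=eM^je$, so the elements $x_j$ define a map of weight
graded dg algebras
\[
u\colon U_h\otimes k\longrightarrow T_A(M).
\]
It sends $x_1$ to a cycle $x\in M$ with non-zero class in
$\HH_0(A;M)$.
From now on we use only $A$, $M$ and $u$.

\step{1}
We reduce to $k=\Q$.
Let $A$ have cells of degree at most $c$, and choose $m$ with
$t_m<\delta m$.
By Lemma \ref{lem:descend}, the algebra $A$, the bound $c$ and the
bimodule $M$ descend to a finitely generated $\Q$-subalgebra
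$R\subset k$.
So does $u$, since $U_h$ has finitely many cells.
After inverting an element of $R$, we may assume that $M^m$ and
$\HH(A;M)$ have free homology, and that the class of $x$ is part of a
basis.

Specialize at a maximal ideal of $R$, whose residue field $K$ is a
number field.
The class of $x$ remains non-zero.
Also $t_m$ is unchanged, so $\dim F<\delta$ still holds by Lemma
\ref{lem:subadditive}.
Finally, $K$ is finite \'etale over $\Q$.
Hence $A$ is smooth and proper over $\Q$, and the Hochschild homology
over $\Q$ agrees with that over $K$.

\step{2}
Now let $k=\Q$.
Choose $c$ and $m$ again, together with $\delta'<\delta$ such that
$t_m\le\delta'm$.
Since $\Q$ is the filtered colimit of the rings $\Sph[1/N]$, we can
descend $A$, $c$, $M$ and $x\in\pi_0M$ to some $\Sph[1/N]$.
We keep the same names for the descended data.
Increasing $N$, we can descend $u$ to the base change to $\Z[1/N]$, in
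such a way that $u(x_1)$ represents the Hurewicz image of $x$.

The spectra $\THH(A;M)$ and $M^j$, for $0\le j\le m$, are perfect
$\Sph[1/N]$-modules.
So for all but finitely many primes $p$, the class of $x$ in
$\HH_0(A_p;M_p)$ is non-zero, and the numbers $t_0,\dots,t_m$ for $M_p$
equal those over $\Q$.
We consider only such primes.

\step{3}
The class $x$ gives a map of pairs $(\Sph,\Sph)\to(A,M)$.
It induces a $C_p$-equivariant map
\[
g\colon\Fp\longrightarrow\HH(A_p;M_p^p).
\]
By naturality of $\varphi$, the element $g^{tC_p}(1)$ is the image of
$[x]\otimes1$ under \eqref{eq:cartier}.
Proposition \ref{prop:cartier} therefore gives $g^{tC_p}\ne0$.

\step{4}
By \eqref{eq:tensor}, the map $\Ind_{C_p}^{\Circ}g$ is the weight $p$
part of the map on Hochschild homology induced by
$\Fp[x_1]\to T_{A_p}(M_p)$.
Using $u$, it factors $\Circ$-equivariantly as
\[
\HH(\Fp[x_1])_{(p)}\longrightarrow\HH(U_h\otimes\Fp)_{(p)}
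\longrightarrow\Ind_{C_p}^{\Circ}\HH(A_p;M_p^p).
\]
By Lemma \ref{lem:connective}, the homology of the middle term lies in
degrees at least $\delta p-1$.
Write $p=qm+r$ with $0\le r<m$.
By Lemma \ref{lem:subadditive}, the homology of the last term lies in
degrees at most
\[
qt_m+t_r+1\le\delta'p+b,
\]
where $b$ does not depend on $p$.
For $p$ large we have $\delta'p+b<\delta p-1$, so the second map is
equivariantly null.

There is a natural equivalence
$(\Ind_{C_p}^{\Circ}Y)^{t\Circ}\simeq Y^{tC_p}[1]$.
Hence $g^{tC_p}=0$, which contradicts Step 3.
\end{proof}

\section{The Serre dimension}
\label{sec:serre}
\setcounter{subsection}{-1}
\setcounter{equation}{-1}

\subsection{Introduction}

From now on, $k$ is algebraically closed of characteristic $0$.
To apply Theorem \ref{thm:trace}, we need morphisms with non-zero
trace, and the Serre duality provides them.
The equivalence $(M\otimes_{A^e}A)^*\simeq\Hom_{A^e}(M,A^*)$ identifies
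$\HH(\cC;F)^*$ with the complex $\Nat(F,S)$ of natural transformations.
The dual of the trace map then becomes the evaluation at $E$,
\begin{equation}\label{eq:evaluation}
\Nat(F,S)\longrightarrow\Hom(FE,SE)\simeq\Hom(E,FE)^*.
\end{equation}

\subsection{Hochschild homology}

\begin{theorem}\label{thm:hh}
Let $\cC$ be saturated.
Then $\HH_i(\cC)=0$ for $|i|>\dim\cC$.
\end{theorem}
\begin{proof}
Let $\cC=\Perf(A)$.
We work in the saturated category $\Perf(A^e)$ of perfect bimodules,
whose Serre functor is $N\mapsto A^*\otimes_AN\otimes_AA^*$.
Take $E=A$, and $F(N)=A^*\otimes_AN$.
Since $F^m(A^e)=(A^*)^m\otimes A$, we have $\dim F=\dim\cC$.

A bimodule map $v\colon A\to A^*$ of any degree gives a transformation
$\id_{F(N)}\otimes v$ from $F$ to the Serre functor.
Its value at $E$ is
$\id\otimes v\colon A^*\to A^*\otimes_AA^*$.
Since $A^*$ is invertible, every map between these two bimodules has
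this form.
So \eqref{eq:evaluation} is surjective on homology, and the trace on
$\Hom(E,FE)$ is injective on homology.

Now $\Hom(E,FE)\simeq\HH(\cC)^*$.
If $\HH_{-i}(\cC)\ne0$, we thus obtain a morphism $E\to F[-i]E$ with
non-zero trace.
Theorem \ref{thm:trace} gives $\dim\cC-i\ge0$.
The other sign follows from the duality
$\HH_i(\cC)\cong\HH_{-i}(\cC)^*$ \cite{shklyarov}.
\end{proof}

\begin{corollary}\label{cor:cy}
If $S\simeq[d]$, then $\HH^i(\cC)=0$ unless $0\le i\le2d$, and
$\HH^0(\cC)$ is a product of copies of $k$.
\end{corollary}
\begin{proof}
The first claim holds because $\HH^i(\cC)\cong\HH_{d-i}(\cC)$.
In the proof above we now have $F\simeq[d]$.
So every non-zero $z\in\HH^0(\cC)=\pi_0\Hom(E,E)$ has non-zero trace.
If $z^2=0$, then Theorem \ref{thm:trace} would give
$0=\dim\id\ge1/3$.
Hence the finite dimensional commutative algebra $\HH^0(\cC)$ is
reduced.
\end{proof}

\subsection{Auslander--Reiten triangles}

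Let $\cT$ be the homotopy category of a saturated category $\cC$.
It is a Krull--Schmidt category with finite dimensional spaces of
morphisms.
Let $\rad$ be its radical.
Between indecomposable objects, the radical maps are the
non-isomorphisms.

For $E$ indecomposable, let $x_E\colon E\to SE$ be the morphism which
is Serre dual to the functional $\cT(E,E)\to\cT(E,E)/\rad=k$.
It pairs non-trivially with the image of $\id_S$ under
\eqref{eq:evaluation}.
So $\tr x_E\ne0$.

Put $\tau=S[-1]$.
The map $x_E$ is the connecting map of an Auslander--Reiten triangle
\cite[Section I.2]{rvdb}.
By taking direct sums, we get for every object $R$ a triangle
\begin{equation}\label{eq:ar}
\tau R\xrightarrow{\ s\ }\Theta R\xrightarrow{\ t\ }R\longrightarrow SR.
\end{equation}
The maps $s$ and $t$ are radical.
Every radical map out of $\tau R$ factors through $s$, and every
radical map into $R$ factors through $t$.

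Call $\cC$ \textbf{semisimple} if $\cC\simeq\Perf(k)^r$ for some
$r\ge0$.
This is equivalent to $\rad=0$.
Indeed, properness excludes $E\simeq E[i]$ for $E\ne0$ and $i\ne0$.
So if $\rad=0$, then the indecomposable summands of a generator, taken
up to shift and isomorphism, are mutually orthogonal and have
endomorphism complex $k$.

\begin{proposition}\label{prop:gap}
If $\dim\cC<1/3$, then $\cC$ is semisimple.
In particular, this holds if the Serre functor has finite order.
\end{proposition}
\begin{proof}
Suppose some $x_E$ is not an isomorphism.
Then it is radical.
The map $S(x_E)$ is a multiple of $x_{SE}$, which kills radical maps,
so $S(x_E)\circ x_E=0$.
Theorem \ref{thm:trace} gives $\dim\cC\ge1/3$.
Hence every $x_E$ is an isomorphism.
Then $\Theta E=0$ for all $E$, so $\rad=0$.
\end{proof}

The bound is attained by the quiver $A_2$, for which $S^3\simeq[1]$.
Section \ref{sec:tft} uses nothing in this section beyond Proposition
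\ref{prop:gap}.

\subsection{Morphisms of finite length}

For $Y\in\cT$, let $P_Y=\cT(-,Y)$.
This is a projective object of the abelian category of $k$-linear
contravariant functors from $\cT$ to vector spaces.
Call $Y$ \textbf{finite} if $P_Y$ has finite length.
Let $\cJ$ be the ideal of morphisms $Y\to Z$ for which the image of
$P_Y\to P_Z$ has finite length.
It contains every $x_E$, for which the image is simple.
Both notions are invariant under autoequivalences.
Since $\cT(Y,-)^*\cong P_{SY}$, they are also unchanged when $\cT$ is
replaced by $\cT^\op$.

\begin{lemma}\label{lem:blocks}
There is a decomposition $\cC\simeq\cC'\times\cC''$, where every object
of $\cC'$ is finite, and no non-zero object of $\cC''$ is finite.
\end{lemma}
\begin{proof}
Let $Y$ be finite.
By \eqref{eq:ar}, so are all $\Theta^jY$.
Let $Z$ be indecomposable and not finite.
Then every map $Z\to\Theta^jY$ is radical, so it lifts to
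$\Theta^{j+1}Y$.
Hence every map $Z\to Y$ lies in $\rad^j$ for all $j$.
It is therefore zero, because $P_Y$ has finite length.
The same applies to the shifts of $Y$ and $SY$, and the Serre duality
then shows that $\Hom(Y,Z)=0$ as well.
\end{proof}

For the rest of this subsection, we assume that no non-zero object of
$\cC$ is finite.

\begin{lemma}\label{lem:ladder}
We have $\cJ=\rad\circ\cJ=\cJ\circ\rad$, and $\cJ\circ\cJ=0$.
\end{lemma}
\begin{proof}
\step{0}
Let $\iota\colon K\to\Theta R$ be a split monomorphism, with cokernel
$q\colon\Theta R\to R'$.
Choose a splitting $\Theta R=K\oplus R'$.
Then \eqref{eq:ar} gives a Cartesian square
\begin{equation}\label{eq:square}
\begin{tikzcd}
\tau R\arrow{r}{qs}\arrow{d}&R'\arrow{d}\\
K\arrow{r}{t\iota}&R,
\end{tikzcd}
\end{equation}
all of whose arrows are radical.
Its two rows have the same cone.

\step{1}
Fix an indecomposable $E$.
We construct triangles
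\[
K_j\xrightarrow{\ d_j\ }R_j\xrightarrow{\ r_j\ }E
\xrightarrow{\ \alpha_j\ }K_j[1]\qquad(j\ge0),
\]
with $d_j$ radical, and such that
\begin{itemize}
\item[(a)] $\alpha_j\in\cJ$;
\item[(b)] $\Cone(d_j+\rho)\simeq E$ for every
  $\rho\in\rad^2(K_j,R_j)$.
\end{itemize}
We start with $K_0=0$ and $R_0=E$.

Suppose the $j$-th triangle is given.
We have $R_j\ne0$ by (a), since $E$ is not finite.
Write $d_j=t\iota$ with $\iota\colon K_j\to\Theta R_j$.
We claim that $\iota$ is a split monomorphism.
If not, then $K_j=Y\oplus K'$ with $Y\ne0$ and $\iota|_Y$ radical, so
that $d_j|_Y\in\rad^2$.
By (b), we get $E\simeq Y[1]\oplus\Cone(d_j|_{K'})$.
Since $E$ is indecomposable, $d_j|_{K'}$ is an isomorphism.
This is impossible for a radical map to $R_j\ne0$.

We now let $d_{j+1}\colon K_{j+1}\to R_{j+1}$ be the upper row of
\eqref{eq:square}, for this $\iota$.
Its cone is $E$, and the square gives
\begin{equation}\label{eq:rungs}
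r_{j+1}\in r_j\circ\rad,\qquad\alpha_j\in\rad\circ\,\alpha_{j+1}.
\end{equation}

\step{2}
We verify (a) for $j+1$.
It says that the image of $r_{j+1}$ in $P_E$ has finite colength.
Since $r_jd_j=0$, this image equals that of $r_jt$.
The image of $t$ has finite colength in $P_{R_j}$, so the claim follows
from (a) for $j$.

For (b), a map $\rho\in\rad^2(\tau R_j,R_{j+1})$ can be written as
$\rho's$ with $\rho'$ radical.
Then $d_{j+1}+\rho=(q+\rho')s$.
The map $q+\rho'$ is a split epimorphism, with kernel $\iota+\iota'$
for a radical map $\iota'$.
By Step 0, the cone of $d_{j+1}+\rho$ is that of $d_j+t\iota'$.
This is $E$, because $t\iota'\in\rad^2$.

\step{3}
Let $f\colon E\to Z$ lie in $\cJ$.
Then $f\circ\rad^j=0$ for some $j$.
By \eqref{eq:rungs} we have $r_j\in\rad^j$, so $f$ factors through
$\alpha_j$.
By \eqref{eq:rungs} and (a), it follows that $f\in\rad\circ\cJ$.
Thus $\cJ=\rad\circ\cJ$.
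The same argument in $\cT^\op$ gives $\cJ=\cJ\circ\rad$.
Finally, $\cJ$ is now contained in every power of $\rad$, while each
element of $\cJ$ kills some power of $\rad$.
So $\cJ\circ\cJ=0$.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $Y'\to Y\to Y''\to Y'[1]$ be a triangle whose last map lies in
$\cJ$.
Then every map $\beta\colon Y'\to Z$ in $\cJ$ extends to a map
$Y\to Z$ in $\cJ$.
\end{lemma}
\begin{proof}
Let $J=\cJ(-,Z)$.
A simple functor $L$ is the top of $P_R$ for an indecomposable $R$.
By \eqref{eq:ar}, it has a projective resolution
\[
\cdots\longrightarrow P_{\tau R}\longrightarrow P_{\Theta R}
\longrightarrow P_R.
\]
Since $\cJ=\cJ\circ\rad$, the map $J(\Theta R)\to J(\tau R)$ is
surjective.
So $\Ext^2(L,J)=0$.
By induction on the length, $\Ext^2(V,J)=0$ for every $V$ of finite
length.

Take for $V$ the cokernel of $P_Y\to P_{Y''}$, which has finite length
by hypothesis.
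It has the projective resolution
\[
\cdots\longrightarrow P_{Y''[-1]}\longrightarrow P_{Y'}
\longrightarrow P_Y\longrightarrow P_{Y''}.
\]
Since $\cJ\circ\cJ=0$, the element $\beta\in J(Y')$ is a $2$-cocycle.
Hence it is a coboundary, which is the assertion.
\end{proof}

\begin{proposition}\label{prop:all-powers}
For $E$ indecomposable, all Massey powers of $x_E$ are defined.
\end{proposition}
\begin{proof}
Suppose that $x_1,\dots,x_j$ satisfy \eqref{eq:mc}.
For $0\le i\le j$, they define a twisted complex
\[
E_i=E\oplus\tau E\oplus\dots\oplus\tau^iE,
\]
in which the component of the differential from $\tau^aE$ to
$\tau^{a+b}E$ is $\tau^a(x_b)$.
For $1\le i\le j$, there are degreewise split exact sequences which
give triangles
\begin{align}
\tau^iE\longrightarrow E_i&\longrightarrow E_{i-1}
  \xrightarrow{\ \beta_i\ }\tau^iE[1],\label{eq:first}\\
\tau E_{i-1}\longrightarrow E_i&\longrightarrow E
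  \xrightarrow{\ \gamma_i\ }\tau E_{i-1}[1].\label{eq:second}
\end{align}
We choose the $x_j$ inductively, in such a way that all the $\beta_i$
lie in $\cJ$.
To begin with, $\beta_1=x_E\in\cJ$.

Suppose that $\beta_1,\dots,\beta_j\in\cJ$.
By \eqref{eq:first}, each map $P_{E_i}\to P_{E_{i-1}}$ has cokernel of
finite length.
So does their composite $P_{E_j}\to P_E$, and hence $\gamma_j\in\cJ$.
By Lemma \ref{lem:extension}, the map
$\tau\beta_j\colon\tau E_{j-1}\to\tau^{j+1}E[1]$ extends to a map
$\beta_{j+1}\colon E_j\to\tau^{j+1}E[1]$ in $\cJ$.
Since $\tau E_{j-1}\subset E_j$ is degreewise split, we can represent
$\beta_{j+1}$ by a chain map whose restriction is exactly
$\tau\beta_j$.
Let $x_{j+1}$ be its component on $E$.
That $\beta_{j+1}$ is a chain map is the equation \eqref{eq:mc} for
$x_{j+1}$.
\end{proof}

\subsection{The classification}

We use the following known result.
Let a $k$-linear algebraic triangulated category be Krull--Schmidt,
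with every object finite.
If its Auslander--Reiten quiver is connected and has infinitely many
vertices, then it is triangle equivalent to the bounded derived
category of a Dynkin quiver of type $A$, $D$ or $E$.
The shape of the quiver was found by Xiao and Zhu \cite{xz}, and the
equivalence is proved in \cite[Sections 5 and 7]{amiot}.

\begin{theorem}\label{thm:ade}
A non-zero saturated category $\cC$ has $\dim\cC<1$ if and only if
$\cC\simeq\prod_{i=1}^r\Perf(kQ_i)$ for Dynkin quivers $Q_i$ of type
$A$, $D$ or $E$.
In that case $\dim\cC=1-2/h$, where $h$ is the largest of the Coxeter
numbers of the $Q_i$.
\end{theorem}
\begin{proof}
A Dynkin quiver with Coxeter number $h$ has $S^h\simeq[h-2]$; see
\cite{el,kot}.
The dimension of a product is the maximum of the dimensions of the
factors.
So it remains to prove necessity.

Let $\dim\cC<1$, and write $\cC=\cC'\times\cC''$ as in Lemma
\ref{lem:blocks}.
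If $\cC''\ne0$, then Proposition \ref{prop:all-powers} and Theorem
\ref{thm:trace} give $\dim\cC''\ge1-2/h$ for every $h$.
This is a contradiction, so every object of $\cC$ is finite.

The proof of Lemma \ref{lem:blocks} shows that, if there is a non-zero
map $Z\to Y$ between indecomposables, then $Z$ is a summand of some
$\Theta^jY$.
Thus there are no non-zero maps between distinct components of the
Auslander--Reiten quiver, where components are taken to be closed under
$\tau^{\pm1}$.
Since $x_E\colon E\to\tau E[1]$ is non-zero, each component is also
closed under shifts.
It has infinitely many vertices, because the shifts of an
indecomposable are pairwise non-isomorphic.
A generator of $\cC$ has a summand in each component, so there are
finitely many components.

Hence $\cC$ is a finite product of categories to which the quoted
result applies.
Each factor therefore has a generator whose endomorphism algebra has
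homology $kQ$, concentrated in degree $0$.
Such a factor is equivalent to $\Perf(kQ)$.
\end{proof}

\section{Topological field theories}
\label{sec:tft}
\setcounter{subsection}{-1}
\setcounter{equation}{-1}

\subsection{Introduction}

By the \textbf{Morita category of dg categories}, we mean the symmetric
monoidal bicategory of small dg $k$-categories, bimodules, and homotopy
classes of maps of bimodules.
A \textbf{once-extended} theory of dimension $n$ is a symmetric
monoidal functor $Z$ to it from the bordism bicategory.
The latter consists of closed $(n-2)$-manifolds, $(n-1)$-dimensional
bordisms, and diffeomorphism classes of $n$-dimensional bordisms with
corners.
The manifolds are either all oriented, or all $n$-framed.
An $n$-framing of an $(n-2)$-manifold $N$ is a trivialization of
$TN\oplus\R^2$.
A theory defined on the $(\infty,2)$-category of bordisms gives one in
this sense by truncation.

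We use the following standard facts \cite[Section 4.2]{tft}, which do
not depend on the cobordism hypothesis.
Every object $N$ of the bordism bicategory is fully dualizable.
So the perfect modules over $Z(N)$ form a saturated category, which we
again denote by $Z(N)$.
Every bordism has adjoints, so it gives an exact functor between these
categories.
The Serre automorphism of $N$ is sent to the Serre functor of $Z(N)$,
or to its inverse, according to conventions.
In the oriented case, this automorphism is the identity.
In the framed case, it is the cylinder on $N$ framed by the loop
\[
\lambda_N\in\pi_1\mathrm{Map}(N,SO(n))
\]
which rotates the summand $\R^2$ once.

\subsection{Semisimplicity}

For $n$ even and $N$ connected, we need a second loop $\mu_N$.
It is supported on a disc in $N$, and is given there by the clutching
class of $TS^n$ in
\[
\pi_{n-1}SO(n)=\pi_1\mathrm{Map}\bigl((D^{n-2},\partial),SO(n)\bigr).
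\]

\begin{lemma}\label{lem:loops}
Let $n\ge3$, and let $N$ be a connected closed $n$-framed
$(n-2)$-manifold.
If $n$ is odd, then $\lambda_N$ has finite order.
If $n$ is even, then $2\lambda_N\pm\chi(N)\mu_N$ has finite order for a
suitable sign.
\end{lemma}
\begin{proof}
The group $\pi_1\mathrm{Map}(N,SO(n))$ is finitely generated and
abelian.
Its elements give oriented bundles of rank $n$ over $S^2\times N$.
Since $BSO(n)$ is rationally a product of Eilenberg--Mac Lane spaces,
an element is determined modulo torsion by the rational Pontryagin and
Euler classes of its bundle.
These classes depend additively on the element.

The bundle for $\lambda_N$ is $\ell\oplus TN$, where $\ell$ is a plane
bundle over $S^2$ with Euler number $\pm1$.
Its Pontryagin classes vanish, since $TN$ is stably trivial, and its
Euler number is $\pm\chi(N)$.
For $n$ odd, this number is zero.
The bundle for $\mu_N$ is pulled back from $TS^n$ by a map of degree
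$\pm1$.
So its Pontryagin classes vanish, and its Euler number is $\pm2$.
\end{proof}

\begin{theorem}\label{thm:tft}
Let $Z$ be a once-extended theory with values in the Morita category of
dg categories.
Assume it is framed of dimension $n\ge3$, or oriented of dimension
$n\ge2$.
Then $Z(N)$ is semisimple for every object $N$.
\end{theorem}
\begin{proof}
Tensor products of semisimple categories are semisimple, so we may
assume that $N$ is connected.
By Proposition \ref{prop:gap}, it suffices to show that the Serre
functor of $Z(N)$ has finite order.
This is clear in the oriented case.
In the framed case, it follows from Lemma \ref{lem:loops} if $n$ is odd
or $\chi(N)=0$.
It remains to treat framed theories of even dimension $n\ge4$.

\step{0}
Give $\Sigma=S^{n-2}$ the framing which it has as the boundary of the
standard framed disc $D^{n-1}$.
The identity cylinder of $\Sigma$ has a handle decomposition with a
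cancelling pair of handles of indices $1$ and $2$.
The level between them is $S^1\times S^{n-3}$, whose Euler
characteristic is $0$.
So $Z(\Sigma)$ is a retract of a category already known to be
semisimple.

In a semisimple category, every morphism $f$ can be written as $fgf$
for some $g$.
This property passes to retracts.
It implies $\rad=0$, since $1-gf$ is invertible when $f$ is radical.
Thus $Z(\Sigma)$ is semisimple.

\step{1}
The Serre functor of $Z(\Sigma)$ is therefore the identity.
Since $\chi(\Sigma)=2$, Lemma \ref{lem:loops} gives an $m\ge1$ such
that $Z$ sends the cylinder framed by $m\mu_\Sigma$ to the identity
functor, up to equivalence.
Compose this cylinder with $D^{n-1}\colon\emptyset\to\Sigma$.
We find that the value of $Z$ on $D^{n-1}$ is unchanged, up to
equivalence, when its framing is altered in the interior by $m$ times
the class of $TS^n$.

\step{2}
For any connected $N$, the cylinder framed by $m\mu_N$ is obtained from
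the identity cylinder by making this alteration in an embedded disc.
Hence $Z$ sends it to a functor equivalent to the identity of $Z(N)$.
By Lemma \ref{lem:loops}, the Serre functor of $Z(N)$ has finite order.
\end{proof}

\begin{remark}
The hypothesis $n\ge3$ in the framed case cannot be dropped.
For $n=2$, the loop $\lambda_{\mathrm{pt}}$ generates $\pi_1SO(2)=\Z$,
and every saturated category occurs as the value at a point.
Theorem \ref{thm:ade} describes these theories when the Serre dimension
is less than $1$.
\end{remark}

\end{document}
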